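\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sg}{\mathcal S}
\newcommand{\FF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}

\title[Non-uniqueness for NLS on $\mathbb S^5$]{Non-uniqueness in the energy space for the nonlinear Schr\"odinger equation on the five-dimensional sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that uniqueness fails in the energy space for the defocusing equation $i\partial_tu+\Delta u=|u|^\alpha u$ on the round sphere $\mathbb S^5$, for every $1<\alpha\le 4/3$. The equation is energy-subcritical for $\alpha<4/3$. There are arbitrarily small zonal data with a continuum of solutions, all continuous in time with values in $H^1$ and all conserving mass and energy. The proof rests on an averaging estimate for random superpositions of zonal harmonics, which reduces the equation to an infinite chain of kicked rotators.
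\end{abstract}

\maketitle

\section{Introduction}

The Cauchy problem in the energy space for the defocusing equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^\alpha u,\qquad u(0)=u_0,
\end{equation}
is well understood in flat geometries. On $\R^d$ it is globally wellposed in the subcritical range $\alpha<4/(d-2)$, with uniqueness in $C_tH^1$ (\cite{GV}, \cite{K}). On tori, the theory started by Bourgain \cite{B1} now reaches the critical exponent in every dimension \cite{Kw}. For curved compact manifolds, Burq, G\'erard and Tzvetkov treated surfaces and the cubic equation on three-manifolds \cite{BGT1}, and then subquintic nonlinearities on $\mathbb S^3$ \cite{BGT3}. The quintic case on $\mathbb S^3$ was settled in \cite{PTW}. The $H^1$ theory in dimension at least four is stated as an open problem in \cite{BGT3}. G\'erard and Pierfelice \cite{GP} solved it for Hartree equations on four-manifolds and, locally in time, for quadratic equations on $\mathbb S^4$ with zonal data.

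One would like to know how far this program can be continued. The closest negative result we know is that of \cite{BGT2}: on $\mathbb S^6$, subcritical equations do not have a uniformly continuous flow on bounded sets of $H^1$. See also \cite{QSZZ} for recent results of this kind on $\mathbb S^2$. Such statements exclude Picard iteration, but they leave open whether the datum determines the solution. Moreover, they come from highest weight spherical harmonics. A highest weight harmonic of degree $N$, normalized in $H^1(\mathbb S^d)$, has size $N^{(d-5)/4}$, so this mechanism gives nothing in dimension five.

We show that the Cauchy theory breaks down already on $\mathbb S^5$, inside the subcritical range, and at the level of uniqueness.

\begin{teo}\label{main}
Let $1<\alpha\le 4/3$ and $s=2-1/\alpha$, so that $s>1$. There exist zonal functions $u_0$ on $\mathbb S^5$, of arbitrarily small $H^1$ norm, with the following property. For every $T\in(0,1]$, problem \eqref{NLS} has a family of solutions $(u^\eta)_{\eta\in[0,1]}$ on $[0,1]$ such that the functions $u^\eta(T)$ are pairwise distinct. Each $u^\eta$ conserves mass and energy, and for every $\sigma<s$
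$$u^\eta\in C([0,1],H^\sigma(\mathbb S^5)),\qquad e^{-it\Delta}u^\eta\in H^{0.52}((0,1),H^\sigma(\mathbb S^5)).$$
\end{teo}

By the last property, uniqueness fails even in a Bourgain space $X^{1,b}$ with $b>1/2$, which is the type of class used in \cite{BGT3} and \cite{GP}.

Let us describe the construction informally. A zonal harmonic of degree $N$ and $L^2$ norm $AN^{-s}$ evolves nonlinearly at the rate $A^\alpha$. Since $s>1$, finite energy allows $A$ to be a large power of $\log N$, and information can then come down from infinite frequency in finite time. Single harmonics of this size cannot be controlled for a time of order one, because the near-resonances $x^2+y^2\approx2N^2$ make them unstable. We therefore spread the mass over all degrees, with Gaussian coefficients. To this \emph{cloud} we add, at each scale, a \emph{signal} made of many nearly resonant quartets of modes. The quartets of the $j$-th scale are in phase only near the time $1/j$. The mass which they exchange then changes the phases of the next lower scale.

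The main tool is Proposition \ref{avg}. It states that, near such configurations,
$$|u|^\alpha u=\text{a real spectral multiplier applied to }u\ +\ \text{quartet terms}\ +\ \text{small errors}.$$
We can only afford logarithmic losses in this estimate. For this reason we use the recent solution of Bourgain's $\Lambda(4)$ problem for the squares (\cite{L1}, \cite{L2}, \cite{L3}).

Several ideas come from other work. Non-uniqueness through a cascade from infinite frequency appears in fluid models, notably in \cite{P} and \cite{CP}. Resonant quartets are the building blocks of \cite{CKSTT}. Random matrix bounds for the Schr\"odinger equation with Gaussian data go back to \cite{B2}, and the nonperturbative role of resonant terms for such data on spheres was shown in \cite{BCLST}. The rephasing is a form of the classical echo effect.

We make no claim for $\alpha\le1$ or for smooth data. Global wellposedness of the cubic equation on $\mathbb S^4$ is not decided here either.

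In Section 2 we deduce Theorem \ref{main} from the averaging estimate. This estimate is proved in Section 3.

\section{Non-uniqueness via an averaging estimate}

Throughout the paper we set
$$q=\alpha+2,\quad a=400/\alpha,\quad b=0.48,\quad b'=0.46,\quad \ell_M=\log(2+M).$$
Note that $1<s\le5/4$ and $\alpha s=2\alpha-1$. We fix integers $1\ll a_1\ll a_2\ll a_3\ll a_4$, each large in terms of $\alpha$ and the preceding ones. The letters $M,N,N_0,\bar N$ denote powers of two, and $\ell=\ell_N$. Implicit constants may depend on $\alpha$ and the $a_i$. We write $A\lessapprox B$ if $A\lesssim\ell^CB$ with $C$ independent of the $a_i$.

\subsection{Zonal functions and Bourgain spaces}

Let $r\in(0,\pi)$ be the distance to the pole, $\psi=\sin r$ and $f(\zeta)=|\zeta|^\alpha\zeta$. For $0<\varepsilon\le1$, the substitution $u=\varepsilon^{1/\alpha}e^{4it}\psi^{-2}v$ turns \eqref{NLS} into
\begin{equation}\label{eqv}
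i\partial_tv=Hv+\varepsilon\NN(v),\qquad H=-\partial_r^2+2\psi^{-2},\quad \NN(v)=\psi^{-2\alpha}f(v).
\end{equation}
The operator $H$ is conjugate to $4-\Delta$. It has eigenvalues $n^2$, $n\ge2$, and orthonormal eigenfunctions in $L^2(0,\pi)$
$$e_n=\Big(\frac{2n^2}{\pi(n^2-1)}\Big)^{1/2}\Big(\cos nr-\frac{\sin nr}{n}\cot r\Big).$$
With $\mm_n=\min(1,n\psi)$, this formula gives
\begin{gather}
|e_n|\lesssim\mm_n^2,\qquad |e_n'|\lesssim n\mm_n,\qquad|\psi^2(\psi^{-2}e_n)'|\lesssim n\mm_n^2,\label{e1}\\
|e_n-e_{n'}|\lesssim|n-n'|(\psi+1/n)\mm_n^2\quad\text{for }r\le\pi/2,\ n'\simeq n,\label{e2}\\
\int_0^r(e_n^2-1/\pi)=O(1/n).\label{e3}
\end{gather}
Moreover $e_n(\pi-r)=(-1)^ne_n(r)$, and $|e_n|\simeq\mm_n^2$ if $n\psi\le1/2$. Finally $e_n(x/n)\to\sqrt{2/\pi}\,\mathsf e(x)$, where $\mathsf e(x)=\cos x-x^{-1}\sin x$.

We denote by $P_M$ the projector on the modes $M\le n<2M$, and by $v_{<M}$ the part of $v$ with $n<M$. We set
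$$\hat v_n(t)=e^{in^2t}\langle v(t),e_n\rangle,\qquad \|v\|_{X^\beta}=\|\hat v\|_{H^\beta(\R,l^2)}.$$
When $|\beta|<1/2$, functions defined on $[0,T]$, $T\le1$, are extended by zero. The symbol $\|\cdot\|_q$ stands for the $L^q$ norm in time at fixed $r$.

\begin{lem}[\cite{L1}, \cite{L2}, \cite{L3}]\label{L4}
$\big\|\sum_{n\le M}c_ne^{-in^2t}\big\|_{L^4(0,2\pi)}\lesssim\ell_M\|c\|_{l^2}$.
\end{lem}

The sharp factor is $\ell_M^{1/4}$. A proof of the weaker form above is included in Section 3.1. By superposition of modulated sums, Lemma \ref{L4} gives a local $L^4$ bound for $c\in H^{0.51}(\R,l^2)$. Since $\sup_{\xi}\sum_n\langle\xi+n^2\rangle^{-0.52}<\infty$, the Cauchy--Schwarz inequality gives an $L^2$ bound for $c\in H^{0.26}(\R,l^2)$. As $q\le10/3$, interpolation yields
\begin{equation}\label{str}
\Big\|\sum_{n\le M}c_n(t)e^{-in^2t}\Big\|_{L^q(-1,2)}\lesssim\ell_M\|c\|_{H^{b'}(\R,l^2)}.
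\end{equation}

\begin{lem}\label{lin}
Let $i\dot c_n=\omega_nc_n+F_n+R_n$ on $[0,T]$, with $\omega_n$ real and $\|\omega_n\|_{L^2}\le\Gamma$, where $\Gamma\ge1$. Put $c^0_n=c_n(0)\exp(-i\int_0^t\omega_n)$. Then, in $l^2$-valued norms, $\|c^0\|_{H^b}\lesssim\Gamma^b\|c(0)\|$ and
$$\|c-c^0\|_{L^\infty}+\Gamma^{-b}\|c-c^0\|_{H^b}\lesssim\|F\|_{L^2}+\Gamma^b\|R\|_{H^{-b}}.$$
\end{lem}

\begin{proof}
Multiplication by $\exp(\pm i\int_0^t\omega_n)$ has norm $1$ on $L^2$ and $O(\Gamma)$ on $H^1$, hence $O(\Gamma^b)$ on $H^{\pm b}$. A primitive of an element of $H^{-b}$ is locally in $H^{1-b}\subset L^\infty\cap H^b$.
\end{proof}

\subsection{The Cauchy data}

Let $\iota=(1,-1,1,-1)$. For integers $\mu,\nu,k$ and $h\in4\Z$, set
$$Y=\begin{pmatrix}\mu&-1\\1&0\end{pmatrix}\begin{pmatrix}k&-1\\h/4&0\end{pmatrix}\begin{pmatrix}\nu+1&\nu\\1&1\end{pmatrix}.$$
The \emph{quartet} with parameters $(k,h)$ is
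$$(n_1,n_2,n_3,n_4)=(Y_{11}+Y_{22},\,Y_{11}-Y_{22},\,Y_{12}-Y_{21},\,Y_{12}+Y_{21}).$$
It satisfies $\sum\iota_ln_l^2=4\det Y=h$. Moreover $n_l=p_lk+O(1+|h|)$, with a remainder independent of $k$, where
$$p=(\mu\nu+\mu+\nu,\ \mu\nu+\mu-\nu,\ \mu\nu-\nu-1,\ \mu\nu+\nu+1).$$
We write $\one_l$ for coordinate vectors and $|c|$ for the $l^1$ norm of an integer vector. Put
$$\mathsf P(x)=\sum_l\iota_l\,\mathsf e(p_lx)^2,\qquad\Sigma(\lambda)=\int_0^\infty x^{-1-2s}\mathsf P(x/\lambda)\mathsf P(x)\,dx.$$

\begin{lem}\label{pat}
One can choose $\mu,\nu$ and $\lambda\ge10$ with the following properties.

i) The $p_l$ are positive and distinct, their ratios lie in $[0.9,1.1]$, and $\int_0^\infty x^{-1-2s}\prod_l\mathsf e(p_lx)\,dx>0$.

ii) If $c\in\Z^4$, $|c|\le8a_4$ and $\sum c_lp_l^2$ is a perfect square, then $c\in m^2\one_l+\Z\iota$ for some $l$ and some integer $m\ge0$.

iii) $\Sigma(\lambda)\ne0$ and $\sum_{m\ge2}m|\Sigma(\lambda^m)|\le|\Sigma(\lambda)|/4$.
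\end{lem}

\begin{proof}
The ratios of the $p_l$ tend to $1$ as $\mu,\nu\to\infty$. Hence i) holds for large $\mu,\nu$ outside finitely many lines.

The $p_l$ form a basis of the polynomials of degree at most one in each of $\mu,\nu$, and their only quadratic relation is $\sum\iota_lp_l^2=0$. If $\sum c_lp_l^2$ is a square in $\mathbb Q[\mu,\nu]$, it is thus the square of a linear form in $p$. Then the diagonal matrix with entries $c-t\iota$ has rank at most one for some $t$, and so $c\in m^2\one_l+\Z\iota$. By Hilbert's irreducibility theorem \cite[Chapter 3]{S}, a polynomial which is not a square takes square values only on a subset of $\Z^2$ of density zero. This gives ii).

Since $|\mathsf P|\lesssim\min(1,x^4)$, we have $|\Sigma(\lambda)|\lesssim\min(1,\lambda^{-2s})$. For $0<\operatorname{Re}z<2s$,
$$\int_0^\infty\lambda^{z-1}\Sigma(\lambda)\,d\lambda=\mathcal M(z)\mathcal M(2s-z),\qquad \mathcal M(z)=\int_0^\infty x^{-z-1}\mathsf P(x)\,dx.$$
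As $\mathsf e^2=\frac\pi2xJ_{3/2}^2$, the Weber--Schafheitlin formula \cite[\S13.41]{W} gives
$$\mathcal M(z)=\frac{\pi\,\Gamma(z)\Gamma(2-z/2)}{2^{z+1}\Gamma(\frac{1+z}2)^2\Gamma(2+z/2)}\sum_l\iota_lp_l^z.$$
By strict convexity and $p_1^2+p_3^2=p_2^2+p_4^2$, the last sum is nonzero at $z=4$ and at $z=2s-4\in(-2,-1)$. So $\mathcal M(z)\mathcal M(2s-z)$ has a pole at $z=4$, and $\Sigma$ cannot vanish identically on $[10,\infty)$. Let $\lambda$ maximize $\lambda|\Sigma(\lambda)|$ there. Then $|\Sigma(\lambda^m)|\le10^{1-m}|\Sigma(\lambda)|$, which implies iii).
\end{proof}

We fix these numbers. The remaining parameters are chosen in this order: $N_0$ large, $\varepsilon$ small, and then the quantities $h_j$, $k_Q$, $g_n$ and the phases introduced below.

\emph{The signal.} Let $K_j=\lfloor\lambda^j\rfloor$. For each $j$ with $K_j\ge N_0$, the $j$-th \emph{layer} consists of $j^{150}$ quartets $Q$, with parameters
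$$k_Q\in[K_j,K_j+K_j^{1/10}],\qquad h_Q=h_j+4d_Q.$$
Here $h_j\in4\Z$ and $|h_j|\le j^{402}$. The numbers $d_Q$ list $j^{110}$ times the $j^{40}$ differences $d-d'$ with $1\le d,d'\le j^{20}$. All these modes will be distinct, and we call $\Sg$ their set. For $n$ in layer $j$ we take
$$|z_n(0)|^2=I_j:=j^{2a-460}K_j^{-2s}.$$

\emph{The cloud.} For $M\ge N_0$, cut $[M,2M)$ into \emph{blocks} $B$, which are intervals of length comparable to $M\ell_M^{-a_4}$. Let $(g_n)$ be a realization of a sequence of independent standard complex Gaussian variables, and put
$$\sigma_n=n^{-s-1/2}(\log n)^a,\qquad G_B=\sum_{n\in B\setminus\Sg}\sigma_ng_ne_n.$$
The Cauchy datum is
\begin{equation}\label{data}
v(0)=\sum_BG_B+\sum_{n\in\Sg}z_n(0)e_n.
\end{equation}
We only use realizations for which $\|G_B\|^2\simeq\sum_{n\in B}\sigma_n^2$ for all $B$. This event has probability close to one when $N_0$ is large. Then $\|P_Mv(0)\|_{L^2}\lesssim\ell_M^aM^{-s}$, so that $\|u_0\|_{H^1}\lesssim\varepsilon^{1/\alpha}$.

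For $\rho>0$ let $f_\rho(\zeta)=\E f(\zeta+\sqrt\rho\,g)$, where $g$ is a standard complex Gaussian variable. Differentiating the identity
$$\E|\zeta+g|^q=\Gamma(1+q/2)\sum_m\binom{q/2}{m}\frac{|\zeta|^{2m}}{m!},$$
we find
$$f_\rho(\zeta)=\gamma_1\rho^{\alpha/2}\zeta+\gamma_3\rho^{\alpha/2-1}|\zeta|^2\zeta+\dots,\qquad\gamma_1,\gamma_3>0.$$
We set
$$\rho_0=\sum_{n\ge N_0}\sigma_n^2e_n^2,\qquad V=\gamma_1\psi^{-2\alpha}\rho_0^{\alpha/2},\qquad W=\gamma_3\psi^{-2\alpha}\rho_0^{\alpha/2-1},$$
and $D_N=\{N^{-3/2}\le\psi\le N^{-1/5}\}$. By Riemann sums, $\rho_0\sim c\,\psi^{2s}\log^{2a}(1/\psi)$ as $\psi\to0$, with $c>0$. For $N\ge N_0^{20}$ we have, on $D_N$,
\begin{equation}\label{VW}
\rho_0\simeq\ell^{2a}\psi^{2s},\qquad V\simeq\ell^{400}\psi^{-1},\qquad W\simeq\ell^{400-2a}\psi^{-1-2s}.
\end{equation}

\subsection{A priori bounds for the truncated equation}

We solve, with the datum \eqref{data},
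\begin{equation}\label{trunc}
i\partial_tv=Hv+\varepsilon(\NN(v))_{<\bar N}.
\end{equation}
The modes $n\ge\bar N$ evolve freely, so this is a finite system of ordinary differential equations with a locally Lipschitz right hand side. Write $v=G+S+w$, where
$$e^{itH}G=\sum_BA_B(t)G_B,\qquad e^{itH}S=\sum_{n\in\Sg}z_n(t)e_n,$$
and $e^{itH}w$ is orthogonal to all the $G_B$ and to all the $e_n$ with $n\in\Sg$. We say that (H) holds on $[0,T]$ if, for all $M$, all $t\in[0,T]$ and all $n\in\Sg$,
\begin{gather*}
\|P_Mv\|_{X^b}\le\ell_M^{1200}M^{-s},\qquad\|P_Mw\|_{X^b}\le\ell_M^{1200-a_1}M^{-s},\qquad|z_n(t)|\le2|z_n(0)|,\\
\|P_Mw(t)\|_{L^2}^2+\sum_{B\subset[M,2M)}(|A_B(t)|-1)^2\|G_B\|^2\le\ell_M^{-2a_1}M^{-2s}.
\end{gather*}

\begin{lem}\label{crude}
Assume {\rm(H)}. Then $\|\NN(v)\|_{L^q_tL^2}\lesssim1$ and
\begin{equation}\label{c1}
\|P_Mv\|_q\lesssim\ell_M^{1201}M^{-s}\mm_M^2,\qquad\|\partial_tP_Mv\|_q\lesssim\ell_M^{1201}M^{2-s}.
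\end{equation}
Both bounds \eqref{c1} hold for $w$ with the additional factor $\ell_M^{-a_1}$. For $M\le N$,
\begin{equation}\label{c2}
\|P_N\NN(v_{<M})\|_{X^{-b}}\lessapprox N^{-2}M^{2-s}.
\end{equation}
Finally, $P_Nv$ has an extension to $\R$ whose norm in $X^{1-b}$ is $\lessapprox N^{-s}$.
\end{lem}

\begin{proof}
The first bound in \eqref{c1} follows from \eqref{str} and \eqref{e1}. Summing it, we get
\begin{equation}\label{c3}
\sum_M\|P_Mv\|_q\lesssim\psi^s\log^{1201}(2/\psi),\qquad\|v-v_{<M}\|_q\lesssim\ell_M^{1201}M^{-s}.
\end{equation}
By (H) we have $\|P_Mv(t)\|_{L^2}\lesssim\ell_M^aM^{-s}$. Hence, up to powers of $\log(2/\psi)$, $|v|\lesssim\psi^{s-1/2}$ and $\|\NN(v)\|_q\lesssim\psi^{s-1-\alpha/2}$. The last exponent exceeds $-1/2$, so Minkowski's inequality bounds $\NN(v)$ in $L^q_tL^2$. The nonlinear term therefore contributes $O(M^{1/2})$ to $\|\partial_tP_Mv\|_q$ and to $\|\partial_tP_Mw\|_q$. Since $2-s>1/2$, the bounds on time derivatives follow.

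Let $y=v_{<M}$ and $Dy=\psi^2\partial_r(\psi^{-2}y)$. As $f$ is $C^2$, the chain rule on the sphere gives
$$|H\NN(y)|\lesssim\psi^{-2\alpha}\big(|y|^\alpha(|y|+|Hy|)+|y|^{\alpha-1}|Dy|^2\big).$$
Up to logarithms, $\|Hy\|_q\lesssim M^{2-s}$. Likewise $\|Dy\|_q^2\lesssim\psi^sM^{2-s}$, by \eqref{e1} and the Cauchy--Schwarz inequality in the dyadic sum. So $\|H\NN(y)\|_{q'}\lesssim\psi^{-1}M^{2-s}$, again up to logarithms. Pair this with $H^{-1}P_N\varphi$, where $\|\varphi\|_{X^b}\le1$, and use $\|H^{-1}P_N\varphi\|_q\lesssim\ell N^{-2}\mm_N^2$. This proves \eqref{c2}.

In the same way, \eqref{c3} gives $\|P_N(\NN(v)-\NN(v_{<N}))\|_{X^{-b}}\lessapprox N^{-s}$. The last assertion then follows from Duhamel's formula.
\end{proof}

We can now state the averaging estimate. For a quartet $Q=(n_1,\dots,n_4)$, put
$$\Pi_Q=e^{ih_Qt}\,\bar z_{n_1}z_{n_2}\bar z_{n_3}z_{n_4}.$$

\begin{prop}\label{avg}
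Let $N_0$ be large enough. For any sequence $(h_j)$ as above, one can choose the $k_Q$ and the $g_n$ so that the following holds for all $\varepsilon\le1$, all phases of the $z_n(0)$, all $\bar N$ and all $T\le1$.

Assume {\rm(H)} on $[0,T]$. Let $N\ge N_0^{20}$ and $\delta=\ell^{-a_1}$. For $N/4\le n<4N$,
$$\widehat{\NN(v)}_n=\omega_n(t)\hat v_n+F_n+R_n,$$
where $\omega_n$ is real, $\|\omega_n\|_{L^2}\lesssim\ell^{1603}$ and $\|R\|_{H^{-b}(\R,l^2)}\lesssim\ell^{-2000}\delta N^{-s}$. Moreover:

i) For $n\notin\Sg$, $\omega_n$ depends only on the block of $n$, and
$$\|(F_n(t))_{n\notin\Sg}\|_{l^2}\lesssim\ell^{-58}\delta N^{-s}.$$

ii) There is a real function $\beta(t)$, independent of $n$, such that for $n$ in a quartet $Q$
\begin{gather*}
\omega_n=\beta(t)+\int_{D_N}\Big(V+2W\sum_{m\in\Sg}|z_m|^2e_m^2-W|z_n|^2e_n^2\Big)e_n^2\,dr,\\
F_n=4C_Q\,\partial_{\bar z_n}\operatorname{Re}\Pi_Q+O(\ell^{-200}|z_n(0)|),\qquad C_Q=\int_{D_N}W\prod_le_{n_l}\,dr.
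\end{gather*}
\end{prop}

By \eqref{VW}, we have $|F_n|\lesssim\ell^{-60}|z_n(0)|$ in case ii).

\begin{prop}\label{boot}
If $\varepsilon$ is small in terms of $N_0$, the solution of \eqref{trunc} exists on $[0,1]$ and satisfies {\rm(H)} there, for all phases and all $\bar N$.
\end{prop}

\begin{proof}
The conditions with $M\ge\bar N$ always hold. The others are finite in number, hold for small $T$, and involve continuous functions of $T$. It is therefore enough to show that (H) implies strict inequalities.

The modes $n<N_0^{20}$ differ from their free evolution by $O(\varepsilon)$ in $L^\infty_tL^2\cap X^b$, by the first assertion of Lemma \ref{crude}. This settles them.

For $N_0^{20}\le N<\bar N$, apply Proposition \ref{avg} and Lemma \ref{lin}, with $\Gamma^b\lesssim\ell^{770}$. Outside $\Sg$, the function $c^0$ of that lemma is a combination of the $G_B$ with coefficients of modulus one. The difference $c-c^0$ is $O(\ell^{-58}\delta N^{-s})$ in $L^\infty$ and $O(\ell^{712}\delta N^{-s})$ in $H^b$. This improves the conditions on $w$ and on the $A_B$. For $n\in\Sg$ we obtain
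\begin{equation}\label{zn}
z_n(t)=z_n(0)\exp\Big(-i\varepsilon\int_0^t\omega_n\Big)\big(1+O(\ell^{-60})\big).
\end{equation}
Finally $\|P_Nv\|_{X^b}\lesssim\ell^{770+a}N^{-s}$, and $770+a<1200$.
\end{proof}

\subsection{Transmission from one layer to the next}

From now on $\varepsilon$ is fixed, constants may depend on it, and $j$ is large. We take $\bar N$ between the layers $J$ and $J+1$. For $j\le J$ we apply Proposition \ref{avg} with the power of two $N$ closest to $p_1K_j$, and we write $D$ for $D_N$.

Let $I_i(1+y_{il}(t))$ be the mean of $|z_{n_l}(t)|^2$ over the quartets of layer $i$. Set $\mathsf P_j=\sum_l\iota_le_{p_lK_j}^2$ and
$$S_{jil}=2\varepsilon\, i^{150}I_i\int_DW\mathsf P_je_{p_lK_i}^2\,dr,\qquad\Omega_j=\varepsilon\int_DV\mathsf P_j\,dr+\sum_{i,l}S_{jil}.$$
Here and below, $i$ runs over $j/8\le i\le3j/2$. By \eqref{VW},
\begin{equation}\label{Sb}
|S_{jil}|\lesssim j^{90}\min(1,\lambda^{2s(j-i)}),\qquad|\Omega_j|\lesssim j^{401}.
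\end{equation}
For a quartet of layer $j$ we claim that
\begin{equation}\label{det}
\varepsilon\sum_l\iota_l\omega_{n_l}=\Omega_j+\sum_{i,l}S_{jil}\,y_{il}+O(j^{-60}).
\end{equation}
Indeed, $\beta$ cancels, and the terms $W|z_n|^2e_n^4$ contribute $O(j^{-60})$. By \eqref{VW}, the layers outside the range of $i$ contribute a negative power of $N$. By \eqref{e2} and $\psi\le N^{-1/5}$, the same is true of the error made in replacing each remaining mode by the corresponding $p_lK_i$.

The number $\Omega_j$ depends neither on the $k_Q$ nor on the $g_n$. We now choose $h_j\in4\Z$ with $|h_j+\Omega_j|\le2$. Let $t_j=1/j$, and choose the phases so that
$$\Pi_Q(0)=I_j^2\exp i\big(\vartheta_j-(h_Q+\Omega_j)t_j\big),$$
with $z_{n_2}(0),z_{n_3}(0),z_{n_4}(0)>0$. In the finitely many layers where $j$ is not large, we take $h_j=0$ and $z_n(0)>0$. \emph{The datum $u_0$ of Theorem \ref{main} is the one for which all the $\vartheta_j$ vanish.} In the truncated problem we keep $\vartheta_j=0$ for $j\neq J$, and we let $\vartheta_J$ vary in $\R$.

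By \eqref{zn} and \eqref{det},
$$\Pi_Q(t)=I_j^2\big(e^{4id_Q(t-t_j)+i\phi_j(t)}+O(j^{-60})\big),$$
where
\begin{equation}\label{phi}
\phi_j(t)=\vartheta_j+(h_j+\Omega_j)(t-t_j)+\sum_{i,l}S_{jil}\int_0^ty_{il}.
\end{equation}
Multiply the equation of $z_{n_l}$ by $\bar z_{n_l}$ and take imaginary parts. The term $R$ is estimated by duality, using (H). We obtain
$$|z_{n_l}(t)|^2-I_j=4\varepsilon\iota_lC_Q\int_0^t\operatorname{Im}\Pi_Q+O(j^{-200}I_j).$$
Let $\kappa_j=4\varepsilon I_j\int_DW\prod_le_{p_lK_j}$. The sums $\sum n_l$ and $\sum p_l$ are even, so the two poles contribute equally to $C_Q$ and to $\kappa_j$. By \eqref{e2}, $4\varepsilon C_QI_j$ differs from $\kappa_j$ by a negative power of $N$. By Lemma \ref{pat} i), $j^{60}\kappa_j$ has a positive limit. Averaging over $Q$, we find
\begin{equation}\label{y}
y_{jl}(t)=\iota_l\kappa_j\int_0^t\chi_j(t'-t_j)\sin\phi_j(t')\,dt'+O(j^{-120}),
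\end{equation}
where $\chi_j(t)=\big|j^{-20}\sum_{d=1}^{j^{20}}e^{4idt}\big|^2$. For $j>J$ we have $y_{jl}=0$.

The function $\chi_j$ has integral $\frac\pi2j^{-20}$ over $[-\pi/4,\pi/4]$, and $\chi_j(t)\lesssim(j^{20}t)^{-2}$ for $|t|\le1$. Hence $|y_{jl}|\lesssim j^{-80}$, and then $|\dot\phi_j|\lesssim j^{11}$ by \eqref{Sb}. Splitting the integral in \eqref{y} at $|t'-t_j|=j^{-15}$, we get
\begin{equation}\label{kick}
y_{jl}(t)=\frac\pi2\iota_l\kappa_jj^{-20}\big(\one_{t>t_j}\sin\phi_j(t_j)+O(j^{-4})\big)\qquad\text{for }|t-t_j|\ge j^{-15}.
\end{equation}
For fixed $m\ge1$, the change of variable $x=K_{j+m}r$ shows that
$$j^{-90}\sum_l\iota_lS_{j,j+m,l}\longrightarrow c\,\Sigma(\lambda^m),$$
with $c>0$ independent of $m$. Also $t_j-t_{j+m}=m/(j(j+m))$. We insert \eqref{kick} into \eqref{phi} and use \eqref{Sb} for dominated convergence. This gives, with some $c_*>0$,
\begin{equation}\label{chain}
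\phi_j(t_j)=\vartheta_j+c_*j^8\Big(\sum_{m=1}^{J-j}m\,\Sigma(\lambda^m)\sin\phi_{j+m}(t_{j+m})+o(1)\Big).
\end{equation}
The term $o(1)$ tends to zero as $j\to\infty$, uniformly in $J\ge j$ and in $\vartheta_J$.

\begin{lem}\label{cover}
There is $j_*$ such that, for $j_*\le j\le J$, the continuous function $\vartheta_J\mapsto\sin\phi_j(t_j)$ takes both values $1$ and $-1$.
\end{lem}

\begin{proof}
For $j=J$, the difference $\phi_J(t_J)-\vartheta_J$ is bounded, and the claim follows. Assume it for $j+1$. By \eqref{chain} and Lemma \ref{pat} iii), the range of $\phi_j(t_j)$ is an interval of length at least $c_*j^8|\Sigma(\lambda)|$. This exceeds $2\pi$ if $j_*$ is large.
\end{proof}

\subsection{Passage to the limit and conservation laws}

We now prove Theorem \ref{main}. Given $T$, fix a large $j\ge j_*$ with $2t_j<T$, and let $\eta\in[0,1]$. By \eqref{kick}, Lemma \ref{cover} and the intermediate value theorem, for every $J>j$ there is $\vartheta_J$ such that the corresponding solution $v^J$ of \eqref{trunc} satisfies
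\begin{equation}\label{val}
y_{j1}(T)=\eta\,\kappa_jj^{-20}.
\end{equation}
We have $\|P_Mv^J(t)\|_{L^2}\lesssim\ell_M^aM^{-s}$, and each mode is equicontinuous in time by Lemma \ref{crude}. Hence a subsequence of the associated functions on the sphere converges in $C([0,1],H^\sigma)$ for every $\sigma<s$. Call the limit $u^\eta$.

The data differ from $u_0$ only in layer $J$, so $u^\eta(0)=u_0$. Since $H^1(\mathbb S^5)\subset L^q$, the limit solves \eqref{NLS}. Identity \eqref{val} involves finitely many modes and passes to the limit. The functions $u^\eta(T)$ are therefore distinct. The bounds of Lemma \ref{crude} pass to the limit as well, and the last of them gives the stated Bourgain regularity.

Mass is conserved because $u^\eta\in C_tH^1\cap C^1_tH^{-1}$. For the energy, let $v$ be the limit of the $v^J$ and set $\mathcal E(v)=\langle Hv,v\rangle+\frac{2\varepsilon}q\int\psi^{-2\alpha}|v|^q$. Equation \eqref{eqv} gives
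$$\frac d{dt}\mathcal E(v_{<M})=2\varepsilon\operatorname{Re}\langle\NN(v_{<M})-\NN(v),\partial_tv_{<M}\rangle.$$
By \eqref{c1} and \eqref{c3}, the $L^1_t$ norm of the right hand side is bounded, up to powers of $\ell_M$, by
$$M^{2-s}\int\psi^{-1}\min(\psi^s,M^{-s})\,dr\lesssim\ell_MM^{2-2s}.$$
This tends to zero because $s>1$. Thus $\mathcal E(v)$ is constant. It is a combination of the mass and the energy of $u^\eta$, so the energy is conserved too. \qed

\section{Averaging estimates}

This section contains the proofs of Lemma \ref{L4} and Proposition \ref{avg}. We use the classical divisor bound in the following form. For a fixed integer $A\ne0$ and any integer $m\ne0$, the equation $x^2-Ay^2=m$ has at most $N^{o(1)}$ integer solutions with $|x|,|y|\le N^C$.

\subsection{Sums with square frequencies}

\begin{proof}[Proof of Lemma \ref{L4}]
The argument is based on the pointwise inequality of \cite{L1}. Let $F$ be the sum, with $\|c\|_{l^2}=1$. For an odd prime $p$, let $\mathsf A_p$ denote averaging over the translations by multiples of $2\pi/p$. The function $m\mapsto(\frac mp)+\one_{p|m}$ equals $1$ on squares. By Gauss sums, its Fourier coefficients modulo $p$ are at most $2p^{-1/2}$. Hence $|F|\le2\sqrt p\,\mathsf A_p|F|$.

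By Jackson's theorem there is a trigonometric polynomial $\Phi$ of degree $M^3$ with $|F|\le\Phi\le|F|+O(1)$. For $P\ge2$, let $\Psi$ be the mean of $\mathsf A_p\Phi-\hat\Phi(0)$ over the primes in $(P,2P]$. Then $|F|\le C\sqrt P(1+|\Psi|)$. There are at least $cP/\log P$ such primes, and at most $3\log M/\log P$ of them divide a given nonzero frequency of $\Phi$. So $\|\Psi\|_{L^2}\lesssim\ell_M/P$, and the set $\{|F|>2C\sqrt P\}$ has measure $O(\ell_M^2P^{-2})$. Since $|F|\le\sqrt M$, summing over dyadic $P$ gives $\|F\|_{L^4}^4\lesssim\ell_M^3$.
\end{proof}

\subsection{Resonances between the signal modes}

Let $\mathcal I=[N^{1/10},N^2)$. Here and below, frequency cutoffs are rounded to powers of two. We consider integer vectors $c$ with $|c|\le8a_4$, indexed by the modes of the layers with $N^{1/10}/8\le p_1K_j\le8N^2$. There are $O(\ell^{151})$ such modes. Set $[c]=\sum c_nn^2$.

We say that $c$ is \emph{trivial on $Q$} if its restriction to $Q$ lies in $\Z\iota$. We write $c\equiv c'$ if $c-c'$ is trivial on every quartet. If $c\equiv0$, then $\sum c_n=0$ and $[c]=O(\ell^{402})$.

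\begin{lem}\label{gen}
If $N_0$ is large, the $k_Q$ can be chosen so that the following holds for all $N\ge N_0$ and all integers $x\in\mathcal I$.

i) If $c\not\equiv0$, then $|[c]|>N^{3/1000}$. In particular the signal modes are distinct.

ii) If $|[c]-x^2|\le N^{2/1000}$, then $c\equiv m^2\one_n$ and $x=mn$ for some $n\in\Sg$ and some integer $m\ge1$. In particular $x\in\Sg$ if $|\sum c_n|\le3$.

iii) Let $x\notin\Sg$. Consider the $c\not\equiv0$ such that $|[c]\pm x^2\pm y^2|\le N^{1/1000}$ for some signs and some integer $y\in\mathcal I$. They fall into $O(1)$ classes, apart from $O(\ell^{151})$ classes all of whose elements satisfy $|c|\ge4$.
\end{lem}

\begin{proof}
Choose the $k_Q$ independently and uniformly. Each relevant one has at least $cN^{1/100}$ possible values, and there are $N^{o(1)}$ vectors $c$. For each vector, or pair of vectors, we shall exclude at most $N^{3/1000+o(1)}$ values of one $k_Q$, the others being fixed. The total probability of exclusion, summed over $N\ge N_0$, is then small.

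Suppose $c$ is nontrivial on $Q$. Write $c=c_Q+c'$, where $c_Q$ is the restriction to $Q$. Then $[c_Q]=Ak_Q^2+A'k_Q+A''$, where $A=O(1)$ is nonzero by Lemma \ref{pat} ii), and $A',A''=N^{o(1)}$. This proves i).

In ii), $c$ is nontrivial on some $Q$. If $[c]-x^2=h$, then
$$(2Ak_Q+A')^2-4Ax^2=A'^2-4A(A''+[c']-h).$$
When the right hand side is nonzero, we exclude $N^{o(1)}$ values of $k_Q$ for each $h$. When it vanishes, $A$ is a square, and $c'\equiv0$ by i). Lemma \ref{pat} ii) then gives $c\equiv m^2\one_n$. Thus $|m^2n^2-x^2|<x$, so $x=mn$.

For iii), let $\tilde c$ and $c$ both satisfy the condition. Suppose that $\tilde c$ is trivial on $Q$ and that $c$ is not. The number $[\tilde c]$ does not depend on $k_Q$. By i) and the divisor bound, it leaves at most $N^{1/1000+o(1)}$ possibilities for $x$. For each of them we argue as in ii), with the unknowns $k_Q$ and $y$. Outside the excluded values, $\pm A$ is a square and $|[c']\pm x^2|\lesssim N^{1/1000}$. By ii) and Lemma \ref{pat} ii),
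$$c\equiv\pm m^2\one_n\pm m'^2\one_{n'},\qquad n'\in Q,\quad n\notin Q,\quad x=mn.$$
Here $m\ge2$ because $x\notin\Sg$. These are the exceptional classes. Once one $\tilde c$ is fixed, every non-exceptional $c$ is trivial wherever $\tilde c$ is, which leaves $O(1)$ classes.
\end{proof}

The \emph{type} of a monomial $\prod\zeta_n^{k_n}\bar\zeta_n^{k'_n}$ is $c=k-k'$. We call the monomial trivial if $c\equiv0$. A trivial monomial is a product of factors $|\zeta_n|^2$, $\zeta_{n_1}\bar\zeta_{n_2}\zeta_{n_3}\bar\zeta_{n_4}$ and conjugates of the latter. Consequently, for $d\le8a_4$,
\begin{equation}\label{triv}
\sum_{\text{trivial, of degree }d}|\text{monomial}|\lesssim\Big(\sum|\zeta_n|^2\Big)^{d/2}.
\end{equation}
Together with Lemma \ref{gen} i), this gives
\begin{equation}\label{mom}
\Big\|\sum_{n\in\Sg\cap\mathcal I}\zeta_ne^{-in^2t}\Big\|_{L^{8a_4}(0,2\pi)}\lesssim\Big(\sum|\zeta_n|^2\Big)^{1/2}.
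\end{equation}

\subsection{Gaussian estimates}

We call \emph{wave} a function $\xi(t)=\sum_{1\le n<N^2}\xi_ne^{-in^2t}$. We write $\langle\xi,\eta\rangle=\sum\xi_n\bar\eta_n$, and $\|\xi\|$ for the associated norm.

\begin{lem}\label{gauss}
Let $X=(X_1,X_2)$ be two waves with disjoint spectra and coefficients $\varsigma_ng_n$, where $\sum|\varsigma_n|^2\le L$, $L\ge1$, and $|\varsigma_n|\le N^{-1/25}$. Let $I\subset[0,1]$ be an interval. Let $\FF(t,\zeta)$ be a function on $I\times\mathbb C^2$ with $|\nabla_\zeta^k\FF|\le L(1+|\zeta|)^3$ for $k\le3$. We write $\FF$ and $\partial_i\FF$ for $\FF(t,X(t))$ and $(\partial_{\zeta_i}\FF)(t,X(t))$.

There is a random variable $\Xi$, with $\|\Xi\|_{L^p}\lesssim(pL)^CN^{-1/30}$ for $p\ge\ell$, such that for all waves $\xi,\eta$ of norm at most one and $\tilde\eta\in\{\eta,\bar\eta\}$,
\begin{gather}
\Big|\int_I(\FF-\E\FF)\bar\xi-\sum_i\langle X_i,\xi\rangle\int_I\E\partial_i\FF\Big|\le\Xi,\label{g1}\\
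\Big|\int_I(\FF-\E\FF)\tilde\eta\bar\xi\Big|\le\Xi+C\big(L\ell(1+\|X\|)\big)^C\sum_i\Big(|\langle X_i,\eta\rangle|+\Big|\int_I\tilde\eta\,\E\partial_i\FF\Big|\Big).\label{g2}
\end{gather}
The constant $C$ is absolute.
\end{lem}

\begin{proof}
We use the rotation argument of Maurey and Pisier \cite{Pi}. Let $X'$ be an independent copy of $X$, with expectation $\E'$. Set
$$X^\phi=X\sin\phi+X'\cos\phi,\qquad\dot X=X\cos\phi-X'\sin\phi.$$
For each $\phi$ these are independent copies of $X$, and
$$\FF-\E\FF=\E'\int_0^{\pi/2}\sum_i\Big(\partial_{\zeta_i}\FF(t,X^\phi)\dot X_i+\partial_{\bar\zeta_i}\FF(t,X^\phi)\overline{\dot X_i}\Big)d\phi.$$
Let $h$ be one of these derivatives, multiplied by $\one_I$. The $L^p$ moments of $\|h\|_{L^4}$ are $O((pL)^C)$. We condition on $X^\phi$ and put $\varsigma=\max|\varsigma_n|$. A quantity will be called \emph{small} if it obeys the bound required of $\Xi$. By Minkowski's inequality, smallness is preserved by $\E'\int d\phi$.

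The Gaussian variable $\int h\dot X_i$ has variance $O(\varsigma^2\|h\|_{L^2}^2)$. Hence $\int_I(\FF-\E\FF)$ is small. This uses one derivative of $\FF$.

Next consider $\int h\dot X_i\bar\xi$, with indices $n$ in $\dot X_i$ and $x$ in $\xi$. The terms $n=x$ give $\langle\dot X_i,\xi\rangle\int h$. The others form a Gaussian vector paired with $\xi$. By the divisor bound for $x^2-n^2$ and Parseval's identity, this vector has mean square norm at most $\varsigma^2N^{o(1)}\|h\|_{L^2}^2$, so it is small. The same holds for $\overline{\dot X_i}$, with no terms removed. By the first step we may replace $\int h$ by its expectation. Since $\E'\int_0^{\pi/2}\dot X_i\,d\phi=X_i$, we obtain \eqref{g1}. This uses two derivatives of $\FF$.

Finally consider $\int h\dot X_i\tilde\eta\bar\xi$ and $\int h\overline{\dot X_i}\tilde\eta\bar\xi$, with index $y$ in $\eta$. Remove the terms with $n=x$, and those with $n=y$, whenever the two corresponding exponentials cancel. What remains is the bilinear form of a Gaussian series $\sum\dot g_n\mathsf M_n$ of matrices of size at most $N^2$. As before, for $\|\eta\|\le1$,
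$$\sum_n\|\mathsf M_n\eta\|^2\le\varsigma^2N^{o(1)}\big(\|h\|_{L^4}^2\|\eta\|_{L^4}^2+\|h\|_{L^2}^2\big)\le\varsigma^2N^{o(1)}\|h\|_{L^4}^2.$$
The second term in the bracket accounts for the removed column. The adjoints satisfy the same bound, by symmetry. The matrix Khintchine inequality (see \cite[Theorem 1.5]{T}) states that, for $p$ at least comparable to the logarithm of the size,
$$\Big\|\,\big\|\sum\dot g_n\mathsf M_n\big\|\,\Big\|_{L^p}\lesssim\sqrt p\,\max\Big(\big\|\sum\mathsf M_n^*\mathsf M_n\big\|,\big\|\sum\mathsf M_n\mathsf M_n^*\big\|\Big)^{1/2}.$$
So this part is small. The terms with $n=x=y$ are small too.

Two kinds of removed terms are left. Those with $n=y$ have modulus $|\langle\dot X_i,\eta\rangle|\,|\int h\bar\xi|$. Here $\E'|\langle X'_i,\eta\rangle|^2\le\varsigma^2$, and by Lemma \ref{L4}
$$\Big|\int h\bar\xi\Big|\lesssim\ell\|h\|_{L^{4/3}}\lesssim L\ell^4(1+\|X^\phi\|)^3.$$
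Those with $n=x$ equal $\langle\dot X_i,\xi\rangle\int h\tilde\eta$, with $h=\one_I\partial_{\zeta_i}\FF(t,X^\phi)$. Apply \eqref{g1} to $X^\phi$ and to $\partial_{\zeta_i}\FF$ or its conjugate. Up to a small quantity, this gives
$$\int h\tilde\eta=\int_I\tilde\eta\,\E\partial_i\FF+O\Big(L^C\sum_k|\langle X_k^\phi,\eta\rangle|\Big).$$
In both cases the Cauchy--Schwarz inequality for $\E'$ yields \eqref{g2}.
\end{proof}

\subsection{Proof of Proposition \ref{avg}}

We take the $k_Q$ from Lemma \ref{gen}. The $g_n$ are chosen in Step 4. We must evaluate $\int_0^T\langle\NN(v),\varphi\rangle\,dt$, where $\varphi$ has spectrum in $[N/4,4N)$ and $\|\varphi\|_{X^b}\le1$. A contribution is \emph{negligible} if it is $\lessapprox\delta^\alpha N^{-s}$. Since $\alpha>1$ and $a_1$ is large, such contributions may be put into $R$. Let $\Lambda=\ell^{a_2}$ and $\tau=\ell^{-a_3}$.

\smallskip\noindent\emph{Step 1. First reductions.}
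The subscripts $-$ and $+$ denote the parts of a function below and above the frequency $N/\Lambda$. By \eqref{c2}, $\NN(v_-)$ is negligible. So we consider $\psi^{-2\alpha}(f(v)-f(v_-))$. By \eqref{c3}, its $L^{q'}$ norm in time is bounded, up to logarithms, by $\Lambda^sN^{-s}\psi^{-1}$. Since $\|\varphi\|_q\lesssim\ell\mm_N^2$, the region $\psi<N^{-3/2}$ is negligible.

If $T<\tau$, then $\|\varphi\|_{X^{b'}}\lesssim\tau^{1/50}$. The whole integral is then negligible, and so are the explicit terms in ii) with $\beta=0$. We may therefore assume $T\ge\tau$, and cut $[0,T]$ into intervals $I$ of length between $\tau/2$ and $\tau$.

To \emph{freeze} $v$ is to replace $\hat v$ on each $I$ by its value at the left endpoint. This freezes $G$, $S$ and $w$ as well. To freeze $\varphi$ is to replace $\hat\varphi$ by its mean on each $I$, which has norm $O(\tau^{-1/2})$. By the $X^{1-b}$ bound of Lemma \ref{crude} and approximation by step functions, freezing changes $P_Mv$ and its three components by $O(\tau^{1/50}\ell_M^CM^{-s})$ in $X^{b'}\cap L^\infty_tL^2$. It changes $\varphi$ by $O(\tau^{1/50})$ in $X^{b'}$.

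\smallskip\noindent\emph{Step 2. The region $\psi>N^{-1/5}$.}
Let $y=v_{<N^{2/5}}$. By \eqref{c3}, we may replace $f(v)-f(v_-)$ by $f'(y)v_+$, where $f'$ is the real differential; the error gains a factor $N^{-1/5}$. Write
$$\psi^{-2\alpha}f'(y)v_+=V_1v_++V_2\bar v_+,$$
where $V_1$ is real. From \eqref{c1}, \eqref{str} and \eqref{e1},
$$\|V_i\|_2+\psi\|\partial_rV_i\|_2+N^{-4/5}\|\partial_tV_i\|_2\lessapprox\psi^{-1}.$$
In particular $\|\one_IV_i\|_{H^{1/4}}\lessapprox N^{1/5}\psi^{-1}$.

Freeze $v_+$ and $\varphi$. Apart from the diagonal part $\sum e_n^2\hat v_n\overline{\hat\varphi_n}$ of $v_+\bar\varphi$, the products $v_+\bar\varphi$ and $\bar v_+\bar\varphi$ only have time frequencies of modulus at least $N/4$. Their $L^2$ norms are at most $N^{-s+o(1)}$, by Lemma \ref{L4}. The off-diagonal terms thus gain $N^{1/5-1/4}$ and are negligible. In the diagonal part we replace $e_n^2$ by $1/\pi$, using \eqref{e3} and an integration by parts in $r$.

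After unfreezing, the contribution of this region is $\int_0^T\beta(t)\langle v,\varphi\rangle\,dt$, where
$$\beta=\frac1\pi\int_{\psi>N^{-1/5}}V_1\,dr,\qquad\|\beta\|_{L^2}\lesssim\ell^{1201\alpha+1}\le\ell^{1603}.$$

\smallskip\noindent\emph{Step 3. Linearization on $D_N$.}
The expression $f(v_-+v_+)-f(v_-)$ has derivative $O((|v_-|+|v_+|)^{\alpha-1}|v_+|)$ with respect to $v_-$. On $D_N$, the modes below $N^{1/10}$ have $L^q$ norm $\lessapprox N^{-1/20}\psi^s$. They may therefore be discarded, and so may the modes above $N^2$. From now on all functions are restricted to the frequencies in $\mathcal I$. For these $\ell_M\simeq\ell$, so that $\|w\|_q\lessapprox\delta\psi^s$.

Let $U=G+S$ and $\mathcal R(U,w)=f(U+w)-f(U)-f'(U)w$. Then
$$f(v)-f(v_-)=T_0+T_1+T_2+\mathcal R(U,w)-\mathcal R(U_-,w_-),$$
where
$$T_0=f(U)-f(U_-),\qquad T_1=f'(U)w_+,\qquad T_2=(f'(U)-f'(U_-))w_-.$$
Since $f''$ is H\"older continuous of order $\alpha-1$,
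$$|\nabla_U\mathcal R|\lesssim|w|^\alpha,\qquad|\nabla_w\mathcal R|\lesssim(|U|+|w|)^{\alpha-1}|w|.$$
By Lemma \ref{crude}, the difference $\mathcal R(U,w)-\mathcal R(U_{<N},w_{<N})$ has $L^{q'}$ norm $\lessapprox\delta^\alpha\psi^{\alpha s}N^{-s}$. It is therefore negligible. For $Z=\mathcal R(U_{<N},w_{<N})-\mathcal R(U_-,w_-)$, the same lemma gives
$$\|Z\|_{q'}\lessapprox\Lambda^s\psi^{\alpha s}N^{-s},\qquad\|\partial_tZ\|_{q'}\lessapprox\delta^\alpha\psi^{\alpha s}N^{2-s}.$$
Extend $Z$ by reflection and cutoff to a function supported in $(-T,2T)$. These bounds are preserved because $T\ge\tau$. Split $\varphi=\partial_t\varphi_1+\varphi_2$, where $\varphi_2$ contains the time frequencies of modulus less than $N^2/32$. Then $\|\varphi_1\|_{X^b}\lesssim N^{-2}$ and $\|\varphi_2\|_{X^{b'}}\lesssim N^{-1/25}$. An integration by parts shows that $Z$ is negligible.

We now freeze everything in $T_0,T_1,T_2$, and replace $f$ by $f_*:=f_{\tau^2\psi^{2s}}$. By the H\"older continuity of $f''$, the error is $\lessapprox\Lambda^s\tau^{(\alpha-1)/50}N^{-s}$, which is negligible.

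In Steps 4 and 5 we fix $r\in D_N$ and an interval $I$, and we set $\theta=\min(N^{-s},\psi^s)$. An error $O(\tau^2\theta\psi^{\alpha s})$ in $\int_IT_k\bar\varphi$ is negligible, since $\int_{D_N}\psi^{-1}dr\lesssim\ell$.

\smallskip\noindent\emph{Step 4. Averaging over the cloud.}
Regard the frozen values $A_B$ and $z_n$ as parameters, subject to
$$\sum_{B\subset[M,2M)}|B|\,|A_B|^2\lesssim M,\qquad|z_n|\le2|z_n(0)|.$$
We apply Lemma \ref{gauss} with $X=(G_-/\psi^s,G_+/\theta)$ to
$$\frac{f_*(U)-f_*(U_-)}{\theta\psi^{\alpha s}}\quad\text{and to the components of}\quad\frac{f_*'(U)-f'_*(U_-)}{\theta\psi^{(\alpha-1)s}}.$$
We also apply it with $X=(G/\psi^s,0)$ to the components of $f'_*(U)/\psi^{\alpha s}$. The signal $S(t)$ provides the dependence of $\FF$ on $t$. Writing the differences as integrals along the segment from $U_-$ to $U$, and using $\theta\le\psi^s$, we see that the hypotheses hold with $L=\tau^{-C}$. The Gaussian coefficients are at most $N^{-1/20+o(1)}$.

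The number of parameters, including $r$ and the endpoints of $I$, is at most a power of $\ell$. When $|g_n|\le N$ for $n<N^2$, all the quantities in the lemma are Lipschitz in the parameters, with constant $N^C$. It is thus enough to consider a net of $\exp(\ell^{C'})$ points. Take $p=\ell^{C'+1}$ and use Markov's inequality. Outside an event of probability $O(1/N)$, estimates \eqref{g1} and \eqref{g2} then hold \emph{for all values of the parameters}, with $\Xi$ replaced by $N^{-1/40}$. We fix a realization for which this is true for all $N\ge N_0^{20}$, and for which the $G_B$ have the required norms. For this realization $\|X\|\le\tau^{-1}$.

We take for $\xi$ a multiple of $\varphi$. We take for $\eta$ a multiple of $w_+/\theta$ in $T_1$, and of $w_-/\psi^s$ in $T_2$. These three waves have norm at most $\tau^{-1}$. The last term of \eqref{g2} is therefore negligible if each quantity in the sum over $i$ is $O(\ell^{-a_4/4})$.

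For $\langle X_i,\eta\rangle$ this follows from orthogonality. On each block, $\sum\hat G_n\overline{\hat w_n}=0$. By \eqref{e2}, $e_n^2$ varies by $O(\ell^{-a_4}(1+M\psi)\mm_M^4)$ on a block contained in $[M,2M)$. Hence
$$\Big|\sum_{M\le n<2M}e_n^2\hat G_n\overline{\hat w_n}\Big|\lessapprox\ell^{-a_4}M^{-2s}(1+M\psi)\mm_M^4.$$
Since $1<s<2$, the right hand side is $\lesssim\ell^{-a_4}\psi^{2s}$ for every $M$, and $\lesssim\ell^{-a_4}\Lambda^s\theta\psi^s$ for $M\ge N/\Lambda$. These are the bounds needed for $T_2$ and $T_1$ respectively. The quantities $\int_I\tilde\eta\,\E\partial_i\FF$ are treated in the next step.

\smallskip\noindent\emph{Step 5. Expansion in the signal.}
Let
$$\rho=\tau^2\psi^{2s}+\sum_{B\subset\mathcal I}|A_B|^2\sum_{n\in B\setminus\Sg}\sigma_n^2e_n^2,$$
and define $\rho_-$ in the same way with the blocks below $N/\Lambda$. Then $\E f_*^{(k)}(U)=f_\rho^{(k)}(S)$ and $\E f_*^{(k)}(U_-)=f^{(k)}_{\rho_-}(S_-)$.

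Put $\zeta_n=z_ne_n/\sqrt\rho$. By (H) and \eqref{VW}, we have $|\rho/\rho_0-1|\lessapprox\delta$ and
\begin{equation}\label{zeta}
|\zeta_n|\lesssim\ell^{-230}\min\big((n\psi)^{2-s},(n\psi)^{-s}\big),\qquad\sum|\zeta_n|^2\lesssim\ell^{-310}.
\end{equation}
The last bound also holds for the coefficients of $S_-/\sqrt{\rho_-}$. To see this, bound $\rho_-$ from below using the dyadic range $M\simeq\min(N/\Lambda,1/\psi)$.

Replace $f_\rho^{(k)}$ and $f^{(k)}_{\rho_-}$, for $k\le2$, by their Taylor polynomials of degree $a_4$ at zero. We claim that, in $L^2(I)$, this changes
\begin{equation}\label{tay}
\begin{aligned}
f_\rho^{(k)}(S)\quad&\text{by }O(\ell^{-a_4}\psi^{(1+\alpha-k)s}),\\
f_\rho^{(k)}(S)-f^{(k)}_{\rho_-}(S_-)\quad&\text{by }O(\ell^{-a_4}\theta\psi^{(\alpha-k)s}).
\end{aligned}
\end{equation}
Indeed, the remainder is $\rho^{(1+\alpha-k)/2}\mathcal T_k(S/\sqrt\rho)$, where
$$|\mathcal T_k(\zeta)|+|\zeta||\nabla\mathcal T_k(\zeta)|\lesssim|\zeta|^{a_4+1}.$$
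The first claim follows from \eqref{mom} and \eqref{zeta}. If $N\psi\le\Lambda$, then $\theta\ge\Lambda^{-s}\psi^s$, and we treat the two terms of the second claim separately. If $N\psi\ge\Lambda$, then $\rho_-\simeq\rho$, $\rho-\rho_-\lessapprox\Lambda^{2s}\theta\psi^s$ and $|S_+|\lessapprox\Lambda^s\theta$. We then use the mean value theorem between $(\rho_-,S_-)$ and $(\rho,S)$. The same argument shows that the polynomial part of the difference has coefficients of size at most $N^{o(1)}\theta\psi^{(\alpha-k)s}$.

We expand the polynomials in the modes of $S$. This produces $N^{o(1)}$ monomials, and one of type $c$ oscillates like $e^{-i[c]t}$. By gauge invariance, $\sum c_n$ equals $1$ for $f_\rho$, $0$ for $\partial_\zeta f_\rho$ and $2$ for $\partial_{\bar\zeta}f_\rho$. It belongs to $\{-1,1,3\}$ for the second derivatives.

Call a term \emph{resonant} if its total time frequency has modulus at most $N^{1/1000}$. If a periodic function $\Theta$ has no resonant terms, then
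\begin{equation}\label{nr}
\Big|\int_I\Theta\Big|\lesssim N^{-1/2000}\|\Theta\|_{L^2(0,2\pi)}.
\end{equation}

The functions $\E\partial_i\FF$ in \eqref{g2} are made of second derivatives of $f_\rho$ and $f_{\rho_-}$, and $w$ has no modes in $\Sg$. By Lemma \ref{gen} ii), their polynomial parts, multiplied by $\tilde\eta$, have no resonant terms. So \eqref{tay} and \eqref{nr} give the bound on $\int_I\tilde\eta\,\E\partial_i\FF$ required in Step 4. We conclude that $\int_I(T_0+T_1+T_2)\bar\varphi$ equals, up to negligible terms,
\begin{equation}\label{model}
\int_I\Big(f_\rho(S)+f'_\rho(S)w-f_{\rho_-}(S_-)-f'_{\rho_-}(S_-)w_-\Big)\bar\varphi+\int_I\partial_\zeta f_\rho(S)\sum_ne_n^2\hat G_n\overline{\hat\varphi_n}.
\end{equation}
By \eqref{tay}, we may replace all the functions here by their Taylor polynomials.

A term in the bracket which involves only $S_-$ and $w_-$ has time frequency $O(N^2/\Lambda^2)$. Its integral against $\bar\varphi$ is at most $N^{-3/2+o(1)}$ times its coefficient, and these coefficients have total modulus at most $N^{o(1)}\psi^{\alpha s}$. As $s\le5/4$, such terms are negligible. Every other term contains a factor from $S_+$, $w_+$ or $G_+$, of norm at most $N^{-s+o(1)}$. By \eqref{nr} and Lemma \ref{L4}, only the resonant ones matter.

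\smallskip\noindent\emph{Step 6. The resonant terms.}
Let $x$ be the index in $\varphi$ and $y$ the index in $w$. There are three kinds of resonant terms. In each, the coefficient of $\overline{\hat\varphi_x}$ will be $\lessapprox N^{-s}$ in $l^2$, so that $\varphi$ can be unfrozen.

(a) \emph{Trivial monomials of $\partial_\zeta f_\rho(S)$.} Let $\psi^{2\alpha}\tilde V(t,r)$ be their sum, which is real. When they multiply $w$, resonance forces $y=x$. By Lemma \ref{gen} i), they are also the only resonant monomials in the last integral of \eqref{model}. With Step 2, they produce $\omega_x\hat v_x$ for $x\notin\Sg$, where
$$\omega_x=\beta+\int_{D_N}\tilde Ve_x^2\,dr.$$
By \eqref{triv}, $|\tilde V|\lesssim\ell^{400}\psi^{-1}$, which gives the bound on $\|\omega_x\|_{L^2}$. Since $s>1$, \eqref{e1} gives $\psi|\partial_r\rho|\lesssim\rho$ and $\sum|\psi\partial_r\zeta_n|^2\lesssim1$. Hence $|\partial_r\tilde V|\lessapprox\psi^{-2}$. Use \eqref{e2} where $N\psi\le\ell^{a_4/2}$, and \eqref{e3} with an integration by parts elsewhere. We find that $\omega_x$ varies by $\lessapprox\ell^{-a_4/2}$ within a block. At negligible cost we make $\omega_x$ constant on blocks and unfreeze $\hat v_x$.

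(b) \emph{Nontrivial monomials of $f_\rho'(S)$, multiplied by $w$ or $\bar w$.} Here $|[c]\pm y^2-x^2|\le N^{1/1000}$. If $x$ were in $\Sg$, Lemma \ref{gen} ii) would give $y\in\Sg$, where $\hat w_y=0$. So $x,y\notin\Sg$. These terms define $F_x$ for $x\notin\Sg$.

Fix a class of types, and let $d$ be the least value of $|c|$ in it. We have $d\ge2$, because $\sum c_n$ is even. A monomial of this class is the product of a factor of degree at least $d$, for which there are $O(1)$ choices, and of a trivial monomial. For $M\le y<2M$, \eqref{triv} and \eqref{zeta} therefore bound the contribution of the class to the matrix entry $(x,y)$ by
$$C\ell^{401-230d}\min(1,M/N)^s.$$
To obtain the last factor when $M\ll N$, note that $|[c]|\gtrsim N^2$ in that case. The first factor of the monomial then contains a mode $n\gtrsim N$, and
$$\int\psi^{-1}(N\psi)^{-s}\mm_M^2\,dr\lesssim(M/N)^s.$$
The class and one of the indices $x,y$ determine the other index up to $O(1)$ choices. By Lemma \ref{gen} iii), all row and column sums are
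$$\lesssim\ell^{401}(\ell^{-460}+\ell^{151-920})\min(1,M/N)^s\lesssim\ell^{-59}\min(1,M/N)^s.$$
Schur's test, the bound $\|P_Mw\|_{L^2}\lesssim\delta M^{-s}$ and summation over the $O(\ell)$ values of $M$ prove i).

(c) \emph{Monomials of $f_\rho(S)$.} By Lemma \ref{gen} ii), resonance means that $x\in\Sg$ and $c\equiv\one_x$. Let $Q$ be the quartet of $x$. In degree one there is only $\zeta_x$. In degree three we have $|\zeta_m|^2\zeta_x$, twice if $m\ne x$ and once if $m=x$, and twice the product of the three other modes of $Q$. By \eqref{triv} and \eqref{zeta}, the higher degrees contribute $O(\ell^{401-620}|z_x(0)|)$.

Finally we replace $\rho$ by $\rho_0$, unfreeze the $z_m$, and restore the modes of $\Sg$ outside $\mathcal I$. Each of these operations costs $O(\ell^{-200}|z_x(0)|)$. Adding the term $\beta z_x$ from Step 2, we obtain ii). This completes the proof of Proposition \ref{avg}. \qed

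\end{document}
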